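\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cc}[theorem]{Crucial Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{explanation}[theorem]{Explanation}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{context}[theorem]{Context}

\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sc}{\mathbb S}
\newcommand{\m}{\mathbf m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\rest}{{\restriction}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cf}{\operatorname{cf}}

\begin{document}

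\title{Corrected limits, dense sets and domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kunen asked whether $2^{\aleph_1}>\aleph_2$ is consistent with the existence of $\aleph_2$ uncountable subsets of $\omega_1$ such that every uncountable subset of $\omega_1$ includes one of them. We show that it is, with $2^{\aleph_1}$ arbitrarily large and without large cardinals. The proof uses a c.c.c. iteration whose limits of countable cofinality are corrected.

We also prove a ZFC theorem on generalized dominating numbers. If $\lambda=\lambda^{<\lambda}$ and $\kappa\ge\lambda^{++}$, then the cofinality of ${}^\kappa\lambda$ is $2^\kappa$, provided that this cofinality is below $\lambda^{+\omega}$ or that $0^\sharp$ does not exist.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\medskip

\noindent\S0\quad Introduction

\noindent\S1\quad Iteration parameters

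\S1A\quad The frame

\S1B\quad The demands on the iteration

\noindent\S2\quad The corrected iteration

\S2A\quad The definition

\S2B\quad Exactness

\S2C\quad The chain condition

\noindent\S3\quad The main conclusion

\S3A\quad The three forcing notions

\S3B\quad Fusion for $\aleph_1$ demands

\S3C\quad The main result

\noindent\S4\quad General cardinals [in ZFC; does not use \S1--\S3]

\section{Introduction}

This work has two aims. The first is to make the continuum large while every uncountable subset of $\omega_1$ keeps an uncountable subset in a fixed model of $2^{\aleph_1}=\aleph_2$. The construction rests on a bounding property for functions on $\omega_1$. The second aim is to show that ZFC obstructs this property for functions on $\omega_2$.

Call a family of uncountable subsets of $\omega_1$ \emph{dense} if every uncountable subset of $\omega_1$ includes a member of it. A dense family has at least $\aleph_2$ members. The dense set problem, studied by Baumgartner \cite{Ba}, asks whether it must have $2^{\aleph_1}$ members. Under CH it must, since there are then $2^{\aleph_1}$ almost disjoint uncountable sets. In general it need not. After adding $\aleph_\omega$ Cohen reals to a model of GCH, each uncountable subset of $\omega_1$ has an uncountable subset added by the first $\aleph_n$ of them, for some $n$. This gives a dense family of size $\aleph_\omega<2^{\aleph_1}$, but the argument depends on $\cf(\aleph_\omega)=\aleph_0$. Kunen asked whether there can be a dense family of size $\aleph_2$ when $2^{\aleph_1}>\aleph_2$; see \cite[Problem 8.4]{Mi}. We know of no earlier solution.

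\begin{theorem}\label{A}
Assume CH, $2^{\aleph_1}=\aleph_2$ and $\chi=\chi^{\aleph_1}\ge\aleph_2$. There are cardinal preserving generic extensions $V\subseteq W_0\subseteq W$ such that:
\begin{enumerate}
\item[(a)] $2^{\aleph_1}=\aleph_2$ in $W_0$, and $2^{\aleph_0}=2^{\aleph_1}=\chi$ in $W$;
\item[(b)] every uncountable set of ordinals in $W$ has an uncountable subset in $W_0$;
\item[(c)] for every $f:\omega_1\to\mathrm{Ord}$ in $W$ there is $S\in W_0$ such that $S(\alpha)$ is finite and contains $f(\alpha)$, for all $\alpha<\omega_1$.
\end{enumerate}
In particular, in $W$ there is a dense family of size $\aleph_2$.
\end{theorem}

For regular $\lambda\le\kappa$ let $\dd(\kappa,\lambda)$ be the cofinality of ${}^\kappa\lambda$ under the pointwise order. So $\dd(\lambda,\lambda)$ is the dominating number $\dd_\lambda$, which for $\lambda=\lambda^{<\lambda}$ can be forced to be smaller than $2^\lambda$ (see \cite{CS}). At the other end, $\dd(\kappa,\lambda)=2^\kappa$ whenever $\kappa^\lambda=\kappa$, by the independent families of \cite{EK} (see \cite{Ha}). The difficult range is $\lambda<\kappa<2^\lambda$. Jech and Prikry \cite{JP} asked whether $\dd(\aleph_1,\aleph_0)<2^{\aleph_1}$ is possible, and \cite{Br} records the question for arbitrary uncountable $\kappa$. The equalities proved in \cite{JP} and \cite{Sz} need special assumptions on the continuum, for example that it is small or real-valued measurable.

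Let $\cf([\nu]^\sigma)$ be the least size of a $\subseteq$-cofinal family of subsets of $\nu$ of size $\le\sigma$.

\begin{theorem}\label{B}
Let $\lambda=\lambda^{<\lambda}$ be infinite, $\kappa\ge\lambda^{++}$ and $\mu=\dd(\kappa,\lambda)$.

1) If $\cf([\kappa]^\lambda)=\kappa$, then $2^\kappa=\cf([\mu]^{\lambda^+})$.

2) We have $\mu=2^\kappa$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\mu<\lambda^{+\omega}$;
\item[(b)] $\kappa<\lambda^{+\omega}$ and $2^\lambda<\lambda^{+\omega}$;
\item[(c)] $0^\sharp$ does not exist.
\end{enumerate}
\end{theorem}

So for $\kappa\ge\aleph_2$ the inequality $\dd(\kappa,\aleph_0)<2^\kappa$ cannot be forced without large cardinals. The theorem also applies to every inaccessible $\lambda$. By \ref{A}(c), for $\lambda=\aleph_0$ the bound $\lambda^{++}$ cannot be lowered to $\lambda^+$. We do not know whether $\cf([\mu]^{\lambda^+})$ can always be replaced by $\mu$.

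The starting point was Shelah's corrected iteration \cite{Sh1126}, devised for his proof in \cite{Sh945} that $\dd_\lambda$ can exceed the covering number of the $\lambda$-meagre ideal. We borrow two themes from it, though no results. The iteration is read off from a combinatorial parameter that serves as scaffolding, and the naive iteration is altered so that its generics behave well under embeddings of index sets.

The proof of \ref{A} goes as follows. The last forcing adds $\chi$ reals by partial functions of size $\aleph_1$. These come from a family that is directed modulo finite sets, and they are copies of only $\aleph_2$ patterns. Each pattern added at a stage of cofinality $\omega_1$ is a generic fusion of the earlier ones. The danger is at limits of countable cofinality, where the direct limit would decide some of the reals completely. There we correct the limit, allowing a condition to promise that finitely many bits stay undecided all the way up.

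Several ingredients have known relatives. The last forcing resembles Grigorieff's \cite{Gr}, and generic fusions go back to Jensen \cite{Je}. The parameters resemble simplified morasses \cite{Ve} and semimorasses \cite{Ko95}. Confining the errors of a chain modulo finite to prescribed countable sets is the idea behind Koszmider's strong chains \cite{Ko98}. In \S4 we use the rule of guessing the first hypothesis consistent with the past, as in \cite{Go} and \cite{HT}.

\begin{notation}
1) Stronger conditions are smaller. A condition in a Boolean algebra is a nonzero element. The \emph{projection} of $r$ to a complete subalgebra is the least element of the subalgebra above $r$. We omit dots on names.

2) A \emph{point} is a pair $(i,n)$ with $n<\omega$, and $i$ is its \emph{row}. A \emph{pattern on $X$} is a partial function from $X\times\omega$ to $2$. A set of points is \emph{free} in a pattern $g$ if it is disjoint from $\dom(g)$. We write $g\subseteq^*h$ if $g\setminus h$ is finite.

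3) An \emph{instruction on $X$} is a finite partial function $b$ from $X\times\omega$ to $\{0,1,\bot\}$. The pattern $g[b]$ is obtained from $g$ by giving each $y\in\dom(b)$ the value $b(y)$, where $\bot$ means ``undefined''.

4) For a pattern, an instruction or a set of points, $\rest Y$ keeps the part in the rows from $Y$, and $\rest Y^c$ keeps the rest. A one-to-one map $f$ on rows acts on all these objects by $f(i,n)=(f(i),n)$.
\end{notation}

\section{Iteration parameters}

\subsection*{1A. The frame}

\begin{hypothesis}
In \S1--\S3 the ground model satisfies the assumptions of \ref{A}.
\end{hypothesis}

\begin{definition}\label{par}
An \emph{iteration parameter} $\m$ consists of an ordinal $\xi(\m)<\omega_2$, its \emph{height}, and of data for each \emph{level} $\eta$ with $0<\eta\le\xi(\m)$. Along with the data we define \emph{arrows} between the levels $\le\xi(\m)$. An arrow is a pair $(f,e)$, where $f:\omega_1\to\omega_1$ is one-to-one and $e\subseteq\omega_1$ is countable. The arrows are the identities $(\mathrm{id},\emptyset)$, the \emph{basic arrows} below, and their compositions under the rule
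\[
(h,e')\circ(f,e)=(hf,\ h[e]\cup e').
\]

1) For $\eta=\zeta+1$ the data are one-to-one maps $f_0,f_1:\omega_1\to\omega_1$ such that $f_0(i)=f_1(j)$ implies $i=j$. The basic arrows are $(f_0,\emptyset)$ and $(f_1,\emptyset)$, from $\zeta$ to $\eta$.

2) For limit $\eta$ the data form a \emph{thread} $\langle\eta_\nu,f_\nu,E_\nu:\nu<\tau\rangle$, where $\tau\le\omega_1$ is a limit ordinal and:
\begin{enumerate}
\item[(a)] the $\eta_\nu$ increase strictly and continuously to $\eta$;
\item[(b)] $f_\nu:\omega_1\to\omega_1$ is one-to-one, and the sets $X_\nu=\ran(f_\nu)$ form a continuous $\subseteq$-chain with union $\omega_1$;
\item[(c)] the $E_\nu\subseteq X_\nu$ form a continuous $\subseteq$-chain of countable sets, with union $\omega_1$ if $\tau=\omega_1$;
\item[(d)] for each $\nu$ some arrow $(k,e)$ from $\eta_\nu$ to $\eta_{\nu+1}$ satisfies $f_\nu=f_{\nu+1}k$ and $f_{\nu+1}[e]\subseteq E_{\nu+1}$;
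\item[(e)] for limit $\delta<\tau$, the thread of $\eta_\delta$ is $\langle\eta_\nu,f_\delta^{-1}f_\nu,f_\delta^{-1}[E_\nu]:\nu<\delta\rangle$.
\end{enumerate}
The basic arrows are $(f_\nu,E_\nu)$, from $\eta_\nu$ to $\eta$.
\end{definition}

\begin{observation}\label{arrow}
In a thread, for $\nu\le\nu'<\tau$ there is an arrow $(k,e)$ from $\eta_\nu$ to $\eta_{\nu'}$ with $f_\nu=f_{\nu'}k$ and $f_{\nu'}[e]\subseteq E_{\nu'}$.
\end{observation}

\begin{proof}
By induction on $\nu'$, using (d) at successors and (e) at limits.
\end{proof}

\begin{explanation}
Each level $\eta$ will carry a pattern $g_\eta$ on $\omega_1$. An arrow $(f,e)$ from $\zeta$ to $\eta$ says that $g_\eta$ extends $fg_\zeta$ with finitely many errors, all in rows from $e$. Successor levels amalgamate two copies of a pattern. Limit levels fuse the patterns along a thread.
\end{explanation}

\subsection*{1B. The demands on the iteration}

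\begin{definition}\label{exact}
Let $\B_\zeta$ be a complete subalgebra of $\B_\eta$, and let $g_\zeta,g_\eta$ be names in these algebras for patterns on $\omega_1$. Let $f:\omega_1\to\omega_1$ be one-to-one, $r\in\B_\eta$ a condition and $b$ an instruction on $\ran(f)$. The pair $(r,b)$ is \emph{exact for $f$} when:
\begin{enumerate}
\item[(a)] $r$ forces $(fg_\zeta)[b]\subseteq g_\eta$;
\item[(b)] if $Z\subseteq\ran(f)\times\omega$ is finite, and $s\in\B_\zeta$ is compatible with $r$ and forces that $Z$ is free in $(fg_\zeta)[b]$, then some condition below $r\wedge s$ forces that $Z$ is free in $g_\eta$.
\end{enumerate}
\end{definition}

\begin{claim}\label{iter}
For every $\m$ and $\eta\le\xi(\m)$ there are a complete Boolean algebra $\B_\eta$ and a $\B_\eta$-name $g_\eta$ for a pattern on $\omega_1$, depending only on the levels $\le\eta$, such that:
\begin{enumerate}
\item[(A)] $\B_\eta$ is c.c.c. and of size $\le\aleph_1$, and each $\B_\zeta$ with $\zeta<\eta$ is a complete subalgebra of it;
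\item[(B)] it is forced that every row has infinitely many points free in $g_\eta$.
\end{enumerate}
Moreover, for every arrow $(f,e)$ from $\zeta$ to $\eta$:
\begin{enumerate}
\item[(C)] it is forced that $fg_\zeta\subseteq^*g_\eta$ and $(fg_\zeta)\rest e^c\subseteq g_\eta$;
\item[(D)] if $Z\subseteq(\ran(f)\setminus e)\times\omega$ is finite and a condition $s\in\B_\zeta$ forces that $Z$ is free in $fg_\zeta$, then some condition of $\B_\eta$ below $s$ forces that $Z$ is free in $g_\eta$;
\item[(E)] for every condition $r\in\B_\eta$ there is a pair $(r',b)$ exact for $f$ with $r'\le r$.
\end{enumerate}
\end{claim}

The proof occupies \S2. Clauses (C)--(E) are trivial for identities, and (C), (D) clearly pass to compositions. By the next claim so does (E). Hence only basic arrows have to be checked.

\begin{claim}\label{comp}
Suppose (E) holds for $f$, from $\zeta$ to $\zeta'$, and $(r_1,b_1)$ is exact for $h$, from $\zeta'$ to $\eta$. Then some pair $(r,b)$ with $r\le r_1$ is exact for $hf$.
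\end{claim}

\begin{proof}
Take $(s_0,b_0)$ exact for $f$, with $s_0$ below the projection of $r_1$ to $\B_{\zeta'}$. Let $r=r_1\wedge s_0$. Let $b$ be $hb_0$ overwritten by $b_1\rest\ran(hf)$. Clause \ref{exact}(a) is immediate.

Let $Z,s$ be as in \ref{exact}(b) for $(r,b)$. Then $s$ is compatible with $s_0$ and forces that $h^{-1}(Z\setminus\dom b_1)$ is free in $(fg_\zeta)[b_0]$. So some condition $s'\le s_0\wedge s$ in $\B_{\zeta'}$ forces that this set is free in $g_{\zeta'}$. On $Z\cap\dom b_1$ the value of $b_1$ is $\bot$. Hence $s'$ forces that $Z$ is free in $(hg_{\zeta'})[b_1]$. As $s'$ is compatible with $r_1$, the exactness of $(r_1,b_1)$ finishes the proof.
\end{proof}

\section{The corrected iteration}

\subsection*{2A. The definition}

We prove \ref{iter} by induction on $\eta$. Completions are always formed by one fixed recipe, so that they contain the earlier algebras.

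Let $\B_0$ be trivial and $g_0=\emptyset$. For $\eta=\zeta+1$ let $\B_\eta=\B_\zeta$ and $g_\eta=f_0g_\zeta\cup f_1g_\zeta$. By \ref{par}(1) this is a pattern, and $g_\eta\rest\ran(f_\ell)=f_\ell g_\zeta$ for $\ell=0,1$. So all the clauses hold, every pair $(r,\emptyset)$ being exact.

\begin{context}
For the rest of \S2, $\eta$ is a limit level with thread $\langle\eta_\nu,f_\nu,E_\nu:\nu<\tau\rangle$. Put
\[
\B^\nu=\B_{\eta_\nu},\qquad g^\nu=f_\nu g_{\eta_\nu},\qquad E=\bigcup_{\nu<\tau}E_\nu,
\]
\[
a_\nu=\bigcup_{\mu\le\nu}g^\mu\rest E_\mu^c,\qquad a=\bigcup_{\nu<\tau}a_\nu .
\]
Facts about the level $\eta_\nu$ are always moved to $X_\nu$ by $f_\nu$.
\end{context}

\begin{observation}\label{obs}
Let $\nu\le\nu'<\tau$. Statements 1)--3) are forced.

1) $g^\nu\subseteq^*g^{\nu'}$ and $g^\nu\rest E_{\nu'}^c\subseteq g^{\nu'}$.

2) $a$ is a pattern. It agrees with $a_\nu$ on the rows in $E_\nu$, and with $g^\nu$ on the rows in $E_{\nu+1}\setminus E_\nu$. Outside $E$ it is the increasing union of the patterns $g^\mu$. Also $a_\nu\rest E_\nu^c=g^\nu\rest E_\nu^c$.

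3) $a_\nu\subseteq^*g^\nu$.

4) If $Z\subseteq(X_\nu\setminus E_{\nu'})\times\omega$ is finite and a condition $s\in\B^\nu$ forces that $Z$ is free in $g^\nu$, then some condition of $\B^{\nu'}$ below $s$ forces that $Z$ is free in $g^{\nu'}$.
\end{observation}

\begin{proof}
Parts 1) and 4) follow from \ref{arrow} and the induction hypothesis. By 1), the restriction of $g^\mu$ to a row $i$ increases with $\mu$ as long as $i\notin E_\mu$. This gives 2). We prove 3) by induction on $\nu$. It is clear for $\nu=0$, and at successors it follows from 1). For limit $\nu$ we even have $a_\nu\subseteq g^\nu$, by \ref{par}(2)(e) and clause (C) at $\eta_\nu$.
\end{proof}

\begin{definition}[The corrected limit]
A \emph{triple} is $(\nu,s,Z)$, where $\nu<\tau$, $s$ is a condition in $\B^\nu$, $Z\subseteq(X_\nu\setminus E)\times\omega$ is finite, and $s$ forces that $Z$ is free in $g^\nu$. Let $(\nu',s',Z')\le(\nu,s,Z)$ mean that $\nu'\ge\nu$, $s'\le s$ and $Z'\supseteq Z$. Let $\B^-$ be the completion of this order.
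\end{definition}

If $\tau=\omega_1$ then $Z$ is always empty, and $\B^-$ is just the direct limit.

\begin{claim}\label{minus}
1) The maps $s\mapsto(\nu,s,\emptyset)$ are complete embeddings of the $\B^\nu$ into $\B^-$, and they extend each other.

2) The triple $(\nu,s,Z)$ forces that $Z$ is free in $a$.

3) If $\tau<\omega_1$, then $\B^-$ is c.c.c.
\end{claim}

\begin{proof}
By \ref{obs}(4), every triple has extensions with arbitrarily large first coordinate. This gives 2), by \ref{obs}(2). It also shows that $(\nu,s,\emptyset)$ and $(\nu',s,\emptyset)$ are equivalent when $s\in\B^\nu$ and $\nu\le\nu'$. The maps preserve order and incompatibility. For $\nu'\ge\nu$, the projection of $s'$ to $\B^\nu$ is a reduction of $(\nu',s',Z)$. This gives 1). For 3), two triples with the same $\nu$ and compatible second coordinates are compatible.
\end{proof}

\begin{definition}
In $V^{\B^-}$ let $\Q$ be the set of pairs $q=(\nu,b)$ such that $\nu<\tau$, $b$ is an instruction on $E_\nu$, and $a_\nu\subseteq g^\nu[b]$. Put $p_q=g^\nu[b]$. Let $q'=(\nu',b')\le q$ mean that $\nu'\ge\nu$, $b'\supseteq b$ and $p_{q'}\supseteq p_q$. A pattern $h$ \emph{satisfies} $q$ if $p_q\subseteq h$ and $b^{-1}(\bot)$ is free in $h$.

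Let $\B_\eta$ be the completion of $\B^-*\Q$. Let $g_\eta$ name the union of the $p_q$ for $q$ in the generic filter on $\Q$.
\end{definition}

Note that $(0,\emptyset)\in\Q$. For pairs with first coordinate $\le\nu$, membership in $\Q$ and the order are decided in $V^{\B^\nu}$.

\begin{claim}\label{Q}
The following are forced.

1) If $q=(\nu,b)\in\Q$, $\nu\le\nu'<\tau$, and $Z\subseteq E_{\nu'}\times\omega$ is finite and free in both $p_q$ and $a_{\nu'}$, then there is $(\nu',b')\le q$ such that $b'$ is $\bot$ on $Z$.

2) Two members of $\Q$ satisfied by the same pattern are compatible.

3) $g_\eta$ satisfies every member of the generic filter, includes $a$, and agrees with $a$ outside $E$. Every point of $E\times\omega$ lies in $\dom(b)$ for some $(\nu,b)$ in the generic filter.
\end{claim}

\begin{proof}
1) On the rows in $E_\nu$ we have $a_{\nu'}\subseteq p_q$, and on the other rows $p_q\subseteq a_{\nu'}$. So $p=p_q\cup a_{\nu'}$ is a pattern in which $Z$ and $b^{-1}(\bot)$ are free. By \ref{obs}, $p\setminus g^{\nu'}$ is finite and lies in rows from $E_{\nu'}$. Let $b'=b\cup(p\setminus g^{\nu'})\cup(Z\times\{\bot\})$. Then $p\subseteq g^{\nu'}[b']$, as required.

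2) Let $q=(\nu,b)$ and $q'=(\nu',b')$ with $\nu\le\nu'$. Then $b''=b\cup b'\cup(p_q\setminus p_{q'})$ is an instruction on $E_{\nu'}$, and $g^{\nu'}[b'']=p_q\cup p_{q'}$. So $(\nu',b'')$ extends both.

3) By 1), the first coordinates in the generic filter are unbounded in $\tau$. This gives the first sentence. For the second, let $q=(\nu,b)$ and $y\in E_\nu\times\omega$. If $y\in\dom(p_q)$, add its value to $b$. Otherwise apply 1) to $\{y\}$.
\end{proof}

\subsection*{2B. Exactness}

A \emph{normal condition} $\langle\nu,s,Z,b\rangle$ is a member $((\nu,s,Z),(\nu,b))$ of $\B^-*\Q$ such that $s$ forces $(\nu,b)\in\Q$ in $\B^\nu$.

\begin{claim}\label{normal}
1) Every member of $\B^-*\Q$ has normal extensions with arbitrarily large $\nu$.

2) If $r=\langle\nu,s,Z_0,b\rangle$ is normal, then $(r,b)$ is exact for $f_\nu$.
\end{claim}

\begin{proof}
1) Extend the first part to a triple $(\nu,s,Z)$ that decides the second part to be $(\nu_0,b_0)$, with $\nu\ge\nu_0$ as large as desired. Every $(\nu,s',Z)$ with $0\ne s'\le s$ in $\B^\nu$ is a triple, so $s$ forces $(\nu_0,b_0)\in\Q$. By \ref{Q}(1), strengthen $s$ in $\B^\nu$ to decide some $b$ with $(\nu,b)\le(\nu_0,b_0)$.

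2) Clause \ref{exact}(a) is clear. Let $Z\subseteq X_\nu\times\omega$ be finite, and let $s_1\in\B^\nu$ be compatible with $r$ and force that $Z$ is free in $g^\nu[b]$. We may assume $s_1\le s$. Then $s_1$ forces that $Z'=(Z\cup Z_0)\rest E_\nu^c$ is free in $g^\nu$.

Put $\nu_0=\nu$. Let $\nu_1<\dots<\nu_n$ list the $\mu\ge\nu$ such that $Z'$ meets a row from $E_{\mu+1}\setminus E_\mu$. Applying \ref{obs}(4) $n$ times, we get a condition $s_2\le s_1$ in $\B^{\nu_n}$ which forces, for each $j\le n$, that $Z'\rest E_{\nu_j}^c$ is free in $g^{\nu_j}$.

The triple $(\nu_n,s_2,Z'\rest E^c)$ extends $(\nu,s,Z_0)$. By \ref{obs}(2) and \ref{minus}(2), it forces that $Z'$ is free in $a$. It also forces that $Z\rest E_\nu$ is free in $a$, since $a\rest E_\nu\subseteq g^\nu[b]$. Now use \ref{Q}(1) to extend $(\nu,b)$ so that $Z\rest E$ gets the value $\bot$. By \ref{Q}(3), the resulting condition forces that $Z$ is free in $g_\eta$.
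\end{proof}

\begin{conclusion}\label{BE}
Clauses (B)--(E) hold for $\eta$.
\end{conclusion}

\begin{proof}
\emph{Clause (B).} If $i\in E_\nu$ and $q=(\nu,b)\in\Q$, then row $i$ has infinitely many points free in $p_q$. They are free in $a_\nu$, so by \ref{Q}(1) any one of them can be given the value $\bot$. Now let $i\notin E$ and let $(\nu,s,Z)$ be a triple with $i\in X_\nu$. Strengthen $s$ to force that some $(i,n)$, with $n$ as large as desired, is free in $g^\nu$. Then add this point to $Z$.

\emph{Clause (C)} for $(f_\nu,E_\nu)$ follows from \ref{obs}(1) and \ref{Q}.

\emph{Clause (D).} Given $s$ and $Z$, strengthen $s$ in $\B^\nu$ to force $(\nu,b)\in\Q$ for some $b$. Since $Z$ avoids the rows in $E_\nu$, it is forced to be free in $g^\nu[b]$. Apply \ref{normal}(2) to $\langle\nu,s,\emptyset,b\rangle$.

\emph{Clause (E).} By \ref{normal}, below any condition there is an exact pair for some $f_{\nu'}$ with $\nu'\ge\nu$. Now use \ref{arrow} and \ref{comp}.
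\end{proof}

\subsection*{2C. The chain condition}

There are at most $\aleph_1$ normal conditions. So, by CH, clause (A) follows once $\B_\eta$ is c.c.c. If $\tau<\omega_1$, this holds by \ref{minus}(3), since $\Q$ is countable. The next claim therefore completes the proof of \ref{iter}.

\begin{cc}
If $\tau=\omega_1$, then $\B_\eta$ is c.c.c.
\end{cc}

\begin{proof}
Let $\delta<\omega_1$ be a limit ordinal. By \ref{par}(2)(e), $\B^\delta$ is the completion of $\B^{-,\delta}*\Q^\delta$. Here $\B^{-,\delta}$ comes from the triples $(\nu,s,Z)$ with $\nu<\delta$ and $Z\subseteq(X_\nu\setminus E_\delta)\times\omega$, and $\Q^\delta=\{(\nu,b)\in\Q:\nu<\delta\}$. The generic pattern of $\Q^\delta$ is $g^\delta$.

\medskip
\noindent\emph{Stage 1: $\B^-$ is c.c.c.}

For each limit $\delta<\omega_1$ let $r_\delta\in\B^{\rho(\delta)}$ be a condition, where $\delta\le\rho(\delta)<\omega_1$. Choose a normal condition $t_\delta=\langle\nu_\delta,s_\delta,Z_\delta,b_\delta\rangle$ of $\B^\delta$ below the projection of $r_\delta$ to $\B^\delta$. By Fodor's lemma, $\nu_\delta=\nu$ for all $\delta$ in some stationary set $S$.

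For $\delta\in S$, apply (E) to the arrow from $\eta_\nu$ to $\eta_{\rho(\delta)}$ given by \ref{arrow}. We get an exact pair $(r'_\delta,d_\delta)$ with $r'_\delta\le r_\delta\wedge t_\delta$, where $d_\delta$ is an instruction on $X_\nu$. Let $u_\delta$ be the projection of $r'_\delta$ to $\B^\nu$. Then $u_\delta\le s_\delta$.

Thin $S$ to an uncountable set in which $\gamma<\delta$ implies that $\rho(\gamma)<\delta$ and that $d_\gamma$ is an instruction on $E_\delta$. As $\B^\nu$ is c.c.c., there are $\gamma<\delta$ in this set with $u=u_\gamma\wedge u_\delta\ne0$.

Now $u$ forces that $Z_\delta$ is free in $g^\nu$. Since $Z_\delta$ avoids the rows in $E_\delta$, it is then free in $g^\nu[d_\gamma]$. By exactness, some condition $r\le u\wedge r'_\gamma$ in $\B^{\rho(\gamma)}$ forces that $Z_\delta$ is free in $g^{\rho(\gamma)}$. So $(\rho(\gamma),r,Z_\delta)$ is a triple of $\B^{-,\delta}$ extending $(\nu,s_\delta,Z_\delta)$, and hence $r\wedge t_\delta\neq0$. This element of $\B^\delta$ is below the projection of $r_\delta$, so it is compatible with $r_\delta$. As $r\le r_\gamma$, the conditions $r_\gamma,r_\delta$ are compatible.

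\medskip
\noindent\emph{Stage 2: $\B^-$ forces that $\Q$ is c.c.c.}

Let $A$ name a maximal antichain of $\Q$. For each pair $q=(\nu,b)$ with $b$ an instruction on $E_\nu$, choose a maximal antichain in $\bigcup_\mu\B^\mu$ whose members decide whether $q\in\Q$ and whether $q\in A$. If a member forces $q\in\Q$, we also require that it specify an element of $A$ and a common extension of that element and $q$.

By Stage 1 these antichains are countable, and for each $\nu$ there are only countably many pairs $q$. So there is a limit $\delta<\omega_1$ such that, for $\nu<\delta$, each of these antichains lies in some $\B^\mu$ with $\mu<\delta$ and specifies only elements of $\Q^\delta$. Then $A^\delta=A\cap\Q^\delta$ has a $\B^{-,\delta}$-name and is predense in $\Q^\delta$.

We shall prove:
\begin{enumerate}
\item[$(*)_1$] $\B_\eta$ forces that $g_\eta$ satisfies some member of $A^\delta$.
\end{enumerate}
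This suffices. Indeed, by \ref{Q}(2),(3) it implies that $A^\delta$ is predense in $\Q$. So $A=A^\delta$ is countable.

Let $r\in\B_\eta$ be a condition. By \ref{BE} we may assume that $(r,d)$ is exact for $f_\delta$. Let $G^\delta\subseteq\B^\delta$ be generic and contain the projection of $r$. Let $G^-$ be its part in $\B^{-,\delta}$, and let $K\subseteq\Q^\delta$ be the induced filter, generic over $V[G^-]$. Put $h=g^\delta[d]$, $d_0=d\rest E_\delta$ and $h_0=g^\delta[d_0]$.

\begin{enumerate}
\item[$(*)_2$] $a_\delta\subseteq h_0\subseteq h$.
\end{enumerate}
[Why? The condition $r$ forces that $g_\eta$ includes both $a_\delta$ and $h$, so these two are compatible. If a point of $\dom(a_\delta)$ were free in $h$, exactness would let us force it to be free in $g_\eta$, which is impossible. So $a_\delta\subseteq h$. Finally, $h_0$ agrees with $h$ on $E_\delta$ and with $a_\delta$ outside $E_\delta$.]

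\begin{enumerate}
\item[$(*)_3$] $h_0$ satisfies some $q_0\in A^\delta$.
\end{enumerate}
[Why? By \ref{Q}(3) at level $\eta_\delta$, there is $q_1=(\nu_1,b_1)\in K$ with $\dom(d_0)\subseteq\dom(b_1)$. For $q=(\nu,b)\le q_1$ in $\Q^\delta$, let $\Phi(q)$ be obtained by overwriting $b$ with $d_0$. By $(*)_2$ we have $a_\nu\subseteq p_q[d_0]$, so $\Phi(q)\in\Q^\delta$. The map $\Phi$ belongs to $V[G^-]$. It is an isomorphism from the cone below $q_1$ onto the cone below $\Phi(q_1)$; its inverse overwrites with the values of $b_1$ on $\dom(d_0)$. By genericity there is $q\in K$ below $q_1$ such that $\Phi(q)$ extends some $q_0\in A^\delta$. Since $g^\delta$ satisfies $q$, the pattern $h_0$ satisfies $\Phi(q)$, and hence $q_0$.]

Write $q_0=(\nu_0,b_0)$. As $h$ includes $h_0$ and agrees with it on $E_\delta$, it also satisfies $q_0$. Take $s\in G^\delta$ forcing this and forcing $q_0\in A^\delta$. Then $s$ is compatible with $r$. By exactness, some condition below $r\wedge s$ forces that $b_0^{-1}(\bot)$ is free in $g_\eta$. It also forces $p_{q_0}\subseteq h\subseteq g_\eta$. This proves $(*)_1$.
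\end{proof}

\section{The main conclusion}

\subsection*{3A. The three forcing notions}

\begin{definition}
1) $\Sc$ is the set of pairs $c=(\m,\pi)$, where $\m$ is an iteration parameter and $\pi:\omega_1\to\chi$ is one-to-one. Put $X_c=\ran(\pi)$, $\B_c=\B_{\xi(\m)}$ and $g_c=\pi g_{\xi(\m)}$. The height of $c$ is $\xi(\m)$.

2) $(\m',\pi')\le(\m,\pi)$ means that $\m$ is an initial segment of $\m'$ and $\pi=\pi'k$ for some arrow $(k,e)$ from $\xi(\m)$ to $\xi(\m')$.

3) We define \emph{legal sequences} $\langle c_\nu,E_\nu:\nu<\tau\rangle$, with $c_\nu=(\m_\nu,\pi_\nu)$, and their \emph{limits}, by induction on $\tau\le\omega_1$. We demand:
\begin{enumerate}
\item[(a)] the $c_\nu$ decrease in $\Sc$ and have strictly increasing heights;
\item[(b)] the $E_\nu\subseteq X_{c_\nu}$ form a continuous chain of countable sets, and $\bigcup_\nu E_\nu=\bigcup_\nu X_{c_\nu}$ if $\tau=\omega_1$;
\item[(c)] some arrow $(k,e)$ witnessing $c_{\nu+1}\le c_\nu$ has $\pi_{\nu+1}[e]\subseteq E_{\nu+1}$;
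\item[(d)] for limit $\delta<\tau$, $c_\delta$ is a limit of the first $\delta$ terms.
\end{enumerate}
For limit $\tau$, a limit of the sequence is any $(\m,\pi)$ of the following form. The map $\pi$ is a bijection from $\omega_1$ onto $\bigcup_\nu X_{c_\nu}$. The parameter $\m$ is the union of the $\m_\nu$ with one more level, whose thread is $\langle\xi(\m_\nu),\pi^{-1}\pi_\nu,\pi^{-1}[E_\nu]:\nu<\tau\rangle$.
\end{definition}

A limit is a condition below every $c_\nu$. When building a legal sequence of length $\omega_1$, we may take as $c_{\nu+1}$ any extension of $c_\nu$ of greater height, and as $E_{\nu+1}$ any large enough countable subset of $X_{c_{\nu+1}}$. The last demand in (b) is met by putting $\pi_\mu[\nu]$ into $E_{\nu+1}$ for all $\mu\le\nu$.

So $\Sc$ adds no new $\omega_1$-sequences of ordinals. A successor level with $f_0=f_1$ raises the height and can put any given $i<\chi$ into $X_c$. By induction on $\zeta<\omega_2$, using distributivity at limits, the conditions of height $\ge\zeta$ are dense.

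\begin{definition}
1) Let $G\subseteq\Sc$ be generic. In $V[G]$ let $\R=\bigcup_{c\in G}\B_c$. Let $W_0$ be a generic extension of $V[G]$ by $\R$.

2) In $W_0$ let $\PP$ be the set of patterns $p$ on $\chi$ such that $p\subseteq^*g_c$ for some $c\in G$, ordered by reverse inclusion. Let $W$ be a generic extension of $W_0$ by $\PP$.
\end{definition}

Each $\B_c$ with $c\in G$ is a regular subalgebra of $\R$. A subset of $\R$ of size $\aleph_1$ belongs to $V$ and lies in a single $\B_c$. So $\R$ is c.c.c., and $|\R|\le\aleph_2$. Hence $W_0$ has the same $\aleph_1$ and $\aleph_2$ as $V$, and satisfies $2^{\aleph_1}=\aleph_2$ and $\chi^{\aleph_1}=\chi$.

The pairs $(c,r)$ with $r\in\B_c$ are dense in $\Sc*\R$, and we use only those. If $(c,r)$ forces an inclusion between patterns that have $\B_c$-names, then $r$ forces it in $\B_c$.

By \ref{iter}(C), $c'\le c$ implies $g_c\subseteq^*g_{c'}$. The forcing $\PP$ is closed under subsets and finite changes. By \ref{iter}(B), each of its conditions leaves infinitely many points of every row free. So $\PP$ adds a function $x:\chi\times\omega\to2$ whose rows are pairwise distinct.

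\begin{observation}\label{norm}
Suppose $(c,r)$ forces that $p\in\PP$ and that the finite set $F$ is free in $p$. Then there are $(c',r')\le(c,r)$, with $c'$ of greater height than $c$, and an instruction $b$ on $X_{c'}$ with value $\bot$ on $F$, such that $(c',r')$ forces $p\subseteq g_{c'}[b]$.
\end{observation}

\begin{proof}
Take $(c',r')$ deciding some $c_0\in G$ with $p\subseteq^*g_{c_0}$, and deciding the finite set $d=p\setminus g_{c_0}$. We may assume that $c'\le c_0$, that $c'$ is higher than $c$, and that $X_{c'}$ contains the rows of $d$ and $F$. The pattern $p^+=g_{c_0}[d\cup(F\times\{\bot\})]$ includes $p$ and has a $\B_{c'}$-name. Strengthen $r'$ in $\B_{c'}$ to decide the finite set $d'=p^+\setminus g_{c'}$. Let $b=d'\cup(F\times\{\bot\})$.
\end{proof}

\begin{claim}\label{cc3}
$\Sc*\R*\PP$ satisfies the $\aleph_3$-c.c.
\end{claim}

\begin{proof}
By \ref{norm}, the conditions $(c,r,g_c[b])$ with $r\in\B_c$ and $b$ an instruction on $X_c$ are dense. There are only $\aleph_2^{\aleph_1}=\aleph_2$ iteration parameters. Given $\aleph_3$ such conditions, apply the $\Delta$-system lemma to the sets $X_c$ and then count. We find two of them, $((\m,\pi),r,g_c[b])$ and $((\m,\pi'),r,g_{c'}[b'])$, such that $\pi^{-1}b=\pi'^{-1}b'$, and $\pi(i)=\pi'(j)$ implies $i=j$.

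Let $\pi''$ be a bijection from $\omega_1$ onto $X_c\cup X_{c'}$. Extend $\m$ by a successor level with the maps $\pi''^{-1}\pi$ and $\pi''^{-1}\pi'$. This gives $c''\le c,c'$ with $g_{c''}[b\cup b']=g_c[b]\cup g_{c'}[b']$. So the two conditions are compatible.
\end{proof}

\subsection*{3B. Fusion for $\aleph_1$ demands}

\begin{cc}\label{key}
The following holds in $W_0$. Let $p\in\PP$, and for $\alpha<\omega_1$ let $D_\alpha$ be a set of pairs such that:
\begin{enumerate}
\item[$\boxplus$] if $p\subseteq p_1\in\PP$ and $F$ is a finite set free in $p_1$, then there is $p_2\in\PP$ such that $p_2\supseteq p_1$, $F$ is free in $p_2$, and $(p_2,F)\in D_\alpha$.
\end{enumerate}
Then there is $p^*\in\PP$ with $p^*\supseteq p$ such that, for each $\alpha$, some $(p_2,F)\in D_\alpha$ has $p_2\subseteq p^*$ and $F$ free in $p^*$.
\end{cc}

\begin{proof}
Work in $V$, and let $(c_0,r_0)$ force the assumptions. We find an extension forcing the conclusion. The assumptions persist when $p$ is strengthened. So by \ref{norm} we may assume that $p=g_{c_0}[b_0]$.

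We build a legal sequence $\langle c_\nu,E_\nu:\nu<\omega_1\rangle$ such that $b_0$ is an instruction on $E_0$. Put $\B^\nu=\B_{c_\nu}$ and $g^\nu=g_{c_\nu}$. Define $a_\nu$ and $\Q$ by the formulas of \S2, the rows now being members of $\chi$. For indices $\le\mu$, these definitions and \ref{Q}(1) depend only on the terms up to $\mu$. So we can use them during the construction.

A \emph{task} is a tuple $(\alpha,\nu,s,b)$, where $\alpha<\omega_1$, $s\le r_0$ is a condition in $\B^\nu$, and $s$ forces that $(\nu,b)\in\Q$ extends $(0,b_0)$. For each $\nu$ there are at most $\aleph_1$ tasks. By bookkeeping, each task is treated at some step $\mu\ge\nu$. At a step with no task we continue in any legal way.

Suppose step $\mu$ treats $(\alpha,\nu,s,b)$. By \ref{Q}(1), choose $s_1\le s$ in $\B^\mu$ and $b_1$ such that $s_1$ forces $(\mu,b_1)\le(\nu,b)$. Let $F=b_1^{-1}(\bot)$. Then $(c_\mu,s_1)$ forces that $p_1=g^\mu[b_1]$ belongs to $\PP$, includes $p$, and leaves $F$ free. Let $p_2$ name a witness to $\boxplus$ for $p_1,F,\alpha$. By \ref{norm}, choose $(c_{\mu+1},s_2)\le(c_\mu,s_1)$ of greater height, and an instruction $b_2$ with value $\bot$ on $F$, such that:
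\begin{enumerate}
\item[$(*)$] $(c_{\mu+1},s_2)$ forces that $g^\mu[b_1]\subseteq p_2\subseteq g^{\mu+1}[b_2]$ and $(p_2,F)\in D_\alpha$.
\end{enumerate}
We may assume $b_2\supseteq b_1$. Choose $E_{\mu+1}$ legally, so that it contains the rows of $b_2$. Then $s_2$ forces
\[
a_{\mu+1}=a_\mu\cup\bigl(g^{\mu+1}\rest E_{\mu+1}^c\bigr)\subseteq g^{\mu+1}[b_2],
\]
because $a_\mu\subseteq g^\mu[b_1]$. So $s_2$ forces that $(\mu+1,b_2)$ belongs to $\Q$ and extends $(\nu,b)$.

Let $c$ be a limit of the sequence, and let $r\in\B_c$ be the normal condition $\langle0,r_0,\emptyset,b_0\rangle$. Then $(c,r)\le(c_0,r_0)$, and $(c,r)$ forces $p\subseteq g_c$.

Fix $\alpha$. Every normal extension $\langle\nu,s,\emptyset,b\rangle$ of $r$ gives a task $(\alpha,\nu,s,b)$. So by \ref{normal}(1), the conditions $\langle\mu+1,s_2,\emptyset,b_2\rangle$ produced for tasks with first entry $\alpha$ are dense below $r$ in $\B_c$. By $(*)$ and \ref{Q}(3), each of them forces, together with $c$, that the corresponding pair $(p_2,F)$ belongs to $D_\alpha$, that $p_2\subseteq g_c$, and that $F$ is free in $g_c$. Hence $(c,r)$ forces that $p^*=g_c$ is as required.
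\end{proof}

\begin{conclusion}\label{read}
In $W_0$, let $\sigma_\alpha$, for $\alpha<\omega_1$, be $\PP$-names for ordinals. For densely many $p\in\PP$ there are finite sets $F_\alpha$, free in $p$, such that $p\cup t$ decides $\sigma_\alpha$ for all $\alpha<\omega_1$ and $t:F_\alpha\to2$.
\end{conclusion}

\begin{proof}
Let $D_\alpha$ consist of the pairs $(p_2,F)$ such that $p_2\cup t$ decides $\sigma_\alpha$ for every $t:F\to2$. To check $\boxplus$, go through the finitely many $t$ in turn. Each time, add $t$ to the current condition, extend to decide $\sigma_\alpha$, and remove $t$ again. Now apply \ref{key}.
\end{proof}

\subsection*{3C. The main result}

\begin{proof}[Proof of Theorem \ref{A}]
Clause (c) follows from \ref{read}. It implies that $\PP$ preserves $\aleph_1$ and $\aleph_2$. The larger cardinals are preserved by \ref{cc3}.

The rows of $x$ show that $2^{\aleph_0}\ge\chi$ in $W$. By \ref{read}, every subset of $\omega_1$ in $W$ is computed from $x$ and a sequence $\langle F_\alpha,\varphi_\alpha:\alpha<\omega_1\rangle\in W_0$, where $F_\alpha$ is a finite set of points and $\varphi_\alpha:{}^{F_\alpha}2\to2$. There are $\chi^{\aleph_1}=\chi$ such sequences. This proves (a).

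By (c), a set of $\aleph_1$ ordinals in $W$ is covered by such a set in $W_0$. So it suffices to prove (b) for subsets of $\omega_1$. Work in $W_0$, and let $p$ force that $A\subseteq\omega_1$ is uncountable. By \ref{read} we may assume that there are finite sets $F_\alpha$, free in $p$, such that $p\cup t$ decides ``$\alpha\in A$'' for every $t:F_\alpha\to2$.

Since $\aleph_1$ is preserved, $p$ forces that for some uncountable $A'\subseteq A$ the sets $F_\alpha$, $\alpha\in A'$, form a $\Delta$-system. Let $p_0\supseteq p$ decide its root $\Delta$, with $\Delta\subseteq\dom(p_0)$. For $\beta<\omega_1$ let
\[
D_\beta=\{(p_2,F):\ p_2\Vdash\alpha\in A\text{ for some }\alpha>\beta\}.
\]

We check $\boxplus$ for $p_0$. Let $p_0\subseteq p_1\in\PP$ and let $F$ be finite and free in $p_1$. Then $F\cap\Delta=\emptyset$. So $p_1$ forces that $F_\alpha\cap F=\emptyset$ for all but finitely many $\alpha\in A'$. Choose $\alpha>\beta$ with $F_\alpha\cap F=\emptyset$ and $p'\supseteq p_1$ forcing $\alpha\in A$, with $F_\alpha\subseteq\dom(p')$. Let $t$ be the restriction of $p'$ to $F_\alpha$. The condition $p\cup t$ decides ``$\alpha\in A$'', and it must decide it positively. So $p_2=p_1\cup t$ is as required.

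By \ref{key} there is $p^*\supseteq p_0$ such that $\{\alpha:p^*\Vdash\alpha\in A\}$ is uncountable. This set belongs to $W_0$, which proves (b). The $\aleph_2$ uncountable subsets of $\omega_1$ that lie in $W_0$ form a dense family in $W$.
\end{proof}

\section{General cardinals}

\begin{hypothesis}
We work in ZFC. The cardinal $\lambda=\lambda^{<\lambda}$ is infinite, $\kappa\ge\lambda^{++}$, $\mu=\dd(\kappa,\lambda)$, and $\rho$ is the ordinal $\lambda^++1$.
\end{hypothesis}

\begin{definition}
Let $I$ be a set. An \emph{$I$-test} on a set $Z$ is a function $T$ that assigns a member $T(z,\bar k)$ of ${}^I\lambda$ to each $z\in Z$ and each sequence $\bar k$ of members of ${}^I\lambda$ of length $<\rho$. A sequence $\bar k=\langle k_\xi:\xi<\rho\rangle$ \emph{catches} $z$ if $T(z,\bar k\rest\xi)\le k_\xi$ pointwise for every $\xi<\rho$. The test is \emph{sharp} if every sequence catches fewer than $\lambda$ members of $Z$.
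\end{definition}

\begin{claim}\label{test}
1) There is a sharp $I$-test on ${}^\lambda2$ with $I$ a singleton.

2) If $\cf([\kappa]^\lambda)=\kappa$, there is a sharp $\kappa$-test on $\mathcal P(\kappa)$.
\end{claim}

\begin{proof}
1) Here the $k_\xi$ are ordinals below $\lambda$. Fix a well-order of ${}^\lambda2$, and fix for each subset of ${}^\lambda2$ of size $\le\lambda$ an enumeration of length $\le\lambda$.

Given $\bar k$, let $y_\xi$ be the first $y\in{}^\lambda2$ such that $y\rest k_\eta\ne y_\eta\rest k_\eta$ for all $\eta<\xi$. Stop when there is no such $y$. Thus $y_\xi$ depends only on $\bar k\rest\xi$. The sequences $y_\xi\rest k_\xi$ are pairwise distinct, and $2^{<\lambda}=\lambda$. So the process stops before $\lambda^+$. Let $Y$ be the set of the $y_\xi$.

For $\xi<\lambda^+$, if $y_\xi$ is defined and differs from $z$, let $T(z,\bar k\rest\xi)$ be the least $k$ with $z\rest k\ne y_\xi\rest k$. If $z\in Y$, let $T(z,\bar k\rest\lambda^+)$ be the index of $z$ in the enumeration of $Y$. In all other cases the value is $0$.

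Suppose $\bar k$ catches $z$. If $z\notin Y$, then $z\rest k_\xi\ne y_\xi\rest k_\xi$ whenever $y_\xi$ is defined, so the process could not have stopped. Hence $z\in Y$, and its index is at most $k_{\lambda^+}<\lambda$. There are fewer than $\lambda$ such $z$.

2) Let $\{u_i:i<\kappa\}$ be cofinal in $[\kappa]^\lambda$. At coordinate $i$, apply the test from 1) to $A\cap u_i$, identifying $\mathcal P(u_i)$ with ${}^\lambda2$. Any $\lambda$ distinct subsets of $\kappa$ have distinct traces on some $u_i$. So one sequence cannot catch them all.
\end{proof}

\begin{cc}\label{learn}
If there is a sharp $\kappa$-test $T$ on $Z$, then $|Z|\le\cf([\mu]^{\lambda^+})$.
\end{cc}

\begin{proof}
Put $\theta=\lambda^{++}$. Since $\theta\cdot\kappa=\kappa$, there is a set $H\subseteq{}^\theta({}^\kappa\lambda)$ of size $\mu$ such that:
\begin{enumerate}
\item[$(*)_1$] for any $f_\alpha\in{}^\kappa\lambda$, $\alpha<\theta$, some $h\in H$ has $f_\alpha\le h(\alpha)$ for all $\alpha$.
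\end{enumerate}
Well-order $H$. Let $\mathcal C$ be a cofinal family of subsets of $H$ of size $\le\lambda^+$, with $|\mathcal C|=\cf([\mu]^{\lambda^+})$. Note that $|\mathcal C|\ge\mu>\lambda^+$.

For $S\subseteq H$ and $\bar z=\langle z_\beta:\beta<\alpha\rangle\in{}^\alpha Z$ with $\alpha\le\theta$, define $h_\xi=h_\xi(S,\bar z)$ by recursion on $\xi<\rho$:
\begin{enumerate}
\item[$(*)_2$] $h_\xi$ is the first $h\in S$ such that $T(z_\beta,\langle h_\eta(\beta):\eta<\xi\rangle)\le h(\beta)$ for all $\beta<\alpha$.
\end{enumerate}
If $\alpha<\theta$ and all the $h_\xi$ exist, let $Y(S,\bar z)$ be the set of members of $Z$ caught by $\langle h_\xi(\alpha):\xi<\rho\rangle$. Otherwise let $Y(S,\bar z)=\emptyset$. In either case $|Y(S,\bar z)|<\lambda$.

Suppose that $|Z|>|\mathcal C|$. Then we can choose $\bar z\in{}^\theta Z$ by recursion so that:
\begin{enumerate}
\item[$(*)_3$] $z_\alpha\notin Y(S,\bar z\rest\alpha)$ for all $\alpha<\theta$ and $S\in\mathcal C$.
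\end{enumerate}
By $(*)_1$, the function $h^*_\xi=h_\xi(H,\bar z)$ exists for every $\xi<\rho$. Choose $S\in\mathcal C$ containing all of them.

Whenever $h\in S$ precedes $h^*_\xi$, there is $\beta(\xi,h)<\theta$ at which $h$ violates the demand on $h^*_\xi$ in $(*)_2$. There are at most $\lambda^+$ such pairs $(\xi,h)$. So some $\alpha<\theta$ lies above all the $\beta(\xi,h)$. By induction on $\xi$,
\[
h_\xi(S,\bar z\rest\alpha)=h^*_\xi\qquad\text{for all }\xi<\rho .
\]
But $\langle h^*_\xi(\alpha):\xi<\rho\rangle$ catches $z_\alpha$, by the definition of the $h^*_\xi$. So $z_\alpha\in Y(S,\bar z\rest\alpha)$, contradicting $(*)_3$.
\end{proof}

We use three standard facts. First, $\cf([\nu]^\sigma)\le\nu$ for infinite $\nu<\sigma^{+\omega}$, with equality if $\sigma<\nu$. Second, if $0^\sharp$ does not exist, Jensen's covering theorem gives $\cf([\nu]^\sigma)=\nu$ whenever $\cf(\nu)>\sigma\ge\aleph_0$. Third, $\cf(\mu)>\kappa$, by diagonalizing in ${}^\kappa({}^\kappa\lambda)\cong{}^\kappa\lambda$.

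\begin{proof}[Proof of Theorem \ref{B}]
1) By \ref{test}(2) and \ref{learn},
\[
2^\kappa\le\cf([\mu]^{\lambda^+})\le\mu^{\lambda^+}\le2^\kappa .
\]

2) \emph{Case (a).} Here $\lambda^+<\kappa<\mu<\lambda^{+\omega}$, so 1) applies and gives $2^\kappa=\mu$.

\emph{Case (b).} We have $2^\lambda\le\mu$. Otherwise $\mu<\lambda^{+\omega}$, and case (a) gives $\mu=2^\kappa\ge2^\lambda$. Next we claim:
\begin{enumerate}
\item[$(*)$] for each $\nu=\lambda^{+n}$ there is $e_\nu:\nu\to{}^\nu\lambda$ such that every function bounds $e_\nu(\beta)$ for fewer than $\lambda$ ordinals $\beta$.
\end{enumerate}
[Why? For $\nu=\lambda$ use the constant functions. Given $e_\nu$, fix one-to-one maps $j_\gamma:\gamma\to\nu$ for $\gamma<\nu^+$. Define $e_{\nu^+}(\beta)$ on $\nu^+\times\nu$ by letting its $\gamma$-th section be $e_\nu(j_\gamma(\beta))$ if $\beta<\gamma$, and zero otherwise. If $\lambda$ many of these functions had a common bound, then a $\gamma$ above their indices would contradict the choice of $e_\nu$.]

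Let $\{u_i:i<\kappa\}$ be cofinal in $[\kappa]^\lambda$, and identify each $\mathcal P(u_i)$ with ${}^\lambda2$. Since $2^\lambda<\kappa^{+\omega}$, there is a cofinal family $\mathcal C$ of subsets of ${}^\lambda2$ of size $\le\kappa$ with $|\mathcal C|\le2^\lambda\le\mu$. For each $A\subseteq\kappa$, all the traces $A\cap u_i$ lie in a single $C\in\mathcal C$.

Fix $C$ and a one-to-one map $j:C\to\kappa$. To each $A$ with all traces in $C$ attach the function $\langle e_\kappa(j(A\cap u_i)):i<\kappa\rangle$, viewed as a member of ${}^{\kappa\times\kappa}\lambda$. By $(*)$, and as in \ref{test}(2), a single function bounds the attached functions of fewer than $\lambda$ sets $A$. Hence $2^\kappa\le|\mathcal C|\cdot\mu\cdot\lambda=\mu$.

\emph{Case (c).} As $\cf(\mu)>\kappa$, we have $\cf([\mu]^{\lambda^+})=\cf([\mu]^\lambda)=\mu$. If $\cf(\kappa)>\lambda$, then 1) gives $2^\kappa=\mu$. If $\cf(\kappa)\le\lambda$, then $\kappa$ is a limit of successor cardinals $\nu\ge\lambda^{++}$, and for these $\mu\ge\dd(\nu,\lambda)=2^\nu$. So $2^{<\kappa}\le\mu$, and
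\[
2^\kappa=(2^{<\kappa})^{\cf(\kappa)}\le\mu^\lambda=\cf([\mu]^\lambda)\cdot2^\lambda=\mu .\qedhere
\]
\end{proof}

\begin{discussion}
1) The assumption $\lambda=\lambda^{<\lambda}$ cannot simply be dropped. Adding Cohen reals to a model of GCH makes $2^{\aleph_3}$ as large as we like, while $\dd(\aleph_3,\aleph_1)=\aleph_4$.

2) The two theorems meet at the choice of $\alpha$ in \ref{learn}. With $\omega_2$ places, the $\aleph_1$ wrong guesses are all refuted below one place. With only $\omega_1$ places the refutations may be cofinal, and \S2--\S3 show that this can be exploited.
\end{discussion}

\end{document}
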